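\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Linear excitation spectrum for one-dimensional quantum gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Landau's linear lower bound on the energy-momentum spectrum of impenetrable bosons, or spinless fermions, on a circle, uniformly in the number of particles at fixed density. It holds at every density and coupling strength for convex repulsive potentials such as the dipolar, van der Waals and Yukawa potentials, with no use of integrability. The proof adapts to the ground state the Wasserstein dissipation method of F.~Bolley, I.~Gentil and A.~Guillin, in which diffusion makes up for a degenerate convexity.
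\end{abstract}

\section*{Introduction}

This paper is about the low-lying spectrum of the Hamiltonian
\begin{equation}\label{eq:H}
H_N=-\sum_{j=1}^N\partial_{x_j}^2+\sum_{i<j}\sum_{m\in\Z}v(|x_i-x_j+mL|),\qquad x_j\in\R/L\Z,
\end{equation}
at fixed density $\rho=N/L$. The particles are impenetrable bosons: wave functions are symmetric and vanish when two particles meet. The vanishing is automatic if $v$ is not integrable at $0$. Girardeau's change of sign \cite{Gir} identifies the model with a gas of spinless fermions, periodic for odd $N$ and antiperiodic for even $N$. The total momentum $P\in\frac{2\pi}{L}\Z$ is conserved, and $E_N(P)$ denotes the lowest energy with momentum $P$.

Since Landau \cite{Lan}, the low energy excitations of a repulsive quantum fluid are expected to be sound waves. In one dimension this is part of Haldane's Luttinger liquid theory \cite{Hal}, which predicts that
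\begin{equation}\label{eq:landau}
E_N(P)-E_N(0)\geq c\,|P|,\qquad |P|\leq\pi\rho,
\end{equation}
with $c>0$ independent of $N$. A restriction on $P$ is needed, because a Galilean boost of momentum $2\pi\rho$ costs only $O(1/N)$. Proving that the phonon velocity is positive in the thermodynamic limit is a well-known open problem; see J.~Derezi\'nski, H.~Cornean and P.~Zi\'n \cite{CDZ}, who formulate it for Bose gases. Upper bounds follow from sum rules \cite{Fey,PS}, whereas \eqref{eq:landau} has to exclude soft modes among all many-body states.

The spectrum is known for exactly solvable gases \cite{Gir,Lieb,Sut}. For bosons, a linear dispersion has also been derived in mean-field and Gross--Pitaevskii limits, where the interaction is rescaled with $N$ \cite{Sei,DN,BBCS}. For weakly coupled fermions on the line, renormalization methods give the asymptotics of correlation functions \cite{BGPS}. For the convex potentials considered below, the best general estimate we know is the fundamental gap theorem \cite{AC}, which gives a gap of order $N^{-3}$. To our knowledge, \eqref{eq:landau} was not known for any non-integrable gas in the continuum.

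\medskip

We assume that, for some $\kappa,b>0$,
\begin{equation}\label{eq:hyp}
r\mapsto v(r)-\kappa e^{-br}\ \text{ is convex on }(0,\infty),\qquad \int_1^\infty|v(r)|\,dr<\infty .
\end{equation}
Then $v$ is positive, convex and strictly decreasing. Examples are all positive multiples of $r^{-s}$ with $s>1$, of $e^{-mr}/r$ and of $e^{-mr}$ with $m>0$. Under \eqref{eq:hyp} we prove \eqref{eq:landau} \emph{at every density and with no smallness condition}, and we show that the spectral gap is of order $1/N$. For the three families of examples we also obtain the matching upper bound. We do not identify the slope at $P=0$ with the thermodynamic speed of sound, and we do not treat penetrable bosons.

Once the particles are ordered, the potential energy is convex, so the ground state is log-concave \cite{BL}. But this convexity degenerates, since $v''$ vanishes at infinity and the distance between two neighbours can be of order $N$. F.~Bolley, I.~Gentil and A.~Guillin \cite{BGG1,BGG2} overcame such a degeneracy for granular media by comparing the Wasserstein distance with its dissipation. They keep the contribution of the diffusion, which is usually discarded, and use it with the Cauchy--Schwarz inequality along segments to cover the region where convexity is missing. We apply this idea, in linearized form, to the Fokker--Planck equation whose equilibrium is the ground state. There are two new points. The constants must not depend on the dimension $N$, and a mode of wave number $p$ may consume only a fraction $O(|p|)$ of the diffusion term. The second point is what makes the energies of many phonons add up.

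\smallskip

Section~\ref{sec1} reduces \eqref{eq:landau} to an inequality on the dissipation. Section~\ref{sec2} proves this inequality and the main result, Theorem~\ref{thm:main}. In Section~\ref{sec3} we deduce bounds on density fluctuations and prove the upper bound on the spectrum.

\section{Dissipation near the ground state}\label{sec1}

Assumption \eqref{eq:hyp} is stable under a change of the unit of length, so we take $\rho=1$ and $L=N\geq2$. Constants never depend on $N$.

Label the particles in cyclic order, with $x_{j+N}=x_j+N$, and let $\bar x$ be the mean of $x_1,\dots,x_N$. Write $x_j=\bar x+j-\frac{N+1}2+y_j$, so that $y$ belongs to $Y=\{y\in\R^{\Z_N}:\sum_jy_j=0\}$. The gaps and their partial sums are
$$
g_j=1+y_{j+1}-y_j,\qquad d_{j,n}=g_j+\dots+g_{j+n-1}=x_{j+n}-x_j .
$$
Up to an additive constant, which we include in $H_N$ from now on, the interaction energy is
\begin{equation}\label{eq:V}
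V(g)=\sum_{j\in\Z_N}\sum_{n\geq1}v(d_{j,n}).
\end{equation}
This function is convex on $(0,\infty)^N$ and decreasing in each $g_j$. Let $h=-\Delta+V$ on the simplex $\Sigma=\{y\in Y: g_j>0\text{ for all }j\}$, with form domain $H^1_0(\Sigma)\cap L^2(V\,dy)$. It has compact resolvent, and its lowest eigenvalue $\cE$ is simple, with a positive eigenfunction.

The operator $h$ commutes with the shift $(\tau y)_j=y_{j+1}$. For $k\in\frac{2\pi}N\Z$, taken modulo $2\pi$, we say that $\Phi$ has \emph{wave number} $k$ if $\Phi\circ\tau=e^{-ik}\Phi$. Let $\eps(k)$ be the lowest eigenvalue of $h-\cE$ on such functions; then $\eps(0)=0$ and $\eps(-k)=\eps(k)$. A cyclic relabelling of the particles maps $(\bar x,y)$ to $(\bar x+1,\tau y)$. Hence the states of momentum $P$ are the functions $e^{iP\bar x}\Phi(y)$ with $\Phi$ of wave number $P$, and $H_N$ acts on them as $P^2/N+h$. In particular
\begin{equation}\label{eq:boost}
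E_N(P)-E_N(0)=\frac{P^2}N+\eps(P).
\end{equation}

We shall compare $\eps$ with the $2\pi$-periodic function
$$
\omega(p)=\sum_{n\geq1}\frac{4\sin^2(np/2)}{n^2},\qquad\text{that is,}\quad \omega(p)=\frac{p\,(2\pi-p)}2\ \text{ on }[0,2\pi].
$$
It is even, and concave and increasing on $[0,\pi]$, hence subadditive. Let $\Omega$ be the convolution operator on $\Z_N$ given by
$$
\langle u,\Omega u\rangle=\sum_{n=1}^N\frac1{n^2}\sum_{j\in\Z_N}|u_{j+n}-u_j|^2 .
$$
Its symbol $\omega_N(p)$ is the sum of the first $N$ terms of the series. Since $n+mN\geq(m+1)n$ for $n\leq N$, and $\pi^2/6<2$, we have
\begin{equation}\label{eq:omega}
\tfrac12\,\omega(p)\leq\omega_N(p)\leq\omega(p)\leq5,\qquad p\in\tfrac{2\pi}N\Z .
\end{equation}

\medskip

In the rest of this section $V$ is replaced by a \emph{regular} potential, by which we mean a smooth, convex, $\tau$-invariant function on the whole of $Y$ which tends to $+\infty$ at infinity. We keep the notation $h,\cE,\eps$. The Appendix approximates \eqref{eq:V} by such potentials.

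By the Brascamp--Lieb theorem \cite[Th.~6.1]{BL}, the normalized ground state $\Psi$ of $h$ is log-concave. Write $d\mu=\Psi^2dy=e^{-U}dy$, so that $A=\nabla^2U\geq0$. Conjugation by $\Psi$ turns $h-\cE$ into the operator $-\cL$ on $L^2(\mu)$, where
$$
\cL=\Delta-\nabla U\cdot\nabla,\qquad\text{with Dirichlet form}\quad \cD(f)=\int|\nabla f|^2d\mu .
$$
For a field $u$ with values in the complexification of $Y$ we let $\cD(u)=\sum_j\cD(u_j)$. The norm of $L^2(\mu)$ is denoted by $\|\cdot\|$.

Along the Fokker--Planck equation with generator $\cL$, the dissipation of $\frac12W_2^2(\nu,\mu)$ at $\nu=\nabla\varphi\#\mu$ is given in \cite{BGG1,BGG2} by
$$
J(\nu|\mu)=\int\Big(\operatorname{tr}\big[\nabla^2\varphi+(\nabla^2\varphi)^{-1}-2I\big]+\big(\nabla U(\nabla\varphi)-\nabla U\big)\cdot(\nabla\varphi-y)\Big)d\mu .
$$
If $\nabla\varphi=y+su$ with $u=\nabla f$ and $f\in\mathcal C_c^\infty$, then as $s\to0$ we have $W_2^2=s^2\|u\|^2$ and $J=s^2\mathcal J(u)+o(s^2)$, where
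$$
\mathcal J(u)=\cD(u)+\int\langle u,Au\rangle\,d\mu .
$$
The first term comes from the diffusion and the second from the convexity. Only this quadratic form will be used.

We need the following standard facts, valid for any smooth convex $U$ (see \cite[Chap.~3]{BGL}). The diffusion $(X_t)$ with generator $\cL$ does not explode. Its semigroup satisfies $|\nabla Q_tf|\leq Q_t|\nabla f|$. The space $\mathcal C_c^\infty$ is a core for $\cL$, and Bochner's identity
\begin{equation}\label{eq:bochner}
\|\cL f\|^2=\mathcal J(\nabla f)
\end{equation}
holds on the domain of $\cL$.

A pointwise bound $A\geq c\,\Omega$, as for a harmonic chain, would lead directly to \eqref{eq:landau}. It is not available for a gas, but the following substitute is enough.

\begin{prop}\label{prop:crit}
Let $V$ be regular. Suppose that, for some $K\geq20$ and all fields $u\in H^1(\mu)$,
\begin{equation}\label{eq:WJ}
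\|\Omega^{1/2}u\|^2\leq4\,\cD(\Omega^{1/2}u)+K\int\langle u,Au\rangle\,d\mu .
\end{equation}
Then $\eps(k)\geq\omega(k)/(4K)$ for all $k$, and every nonzero eigenvalue of $h-\cE$ is at least $\pi^2/(2KN)$.
\end{prop}

\begin{proof}
Let $-\cL f=\lambda f$ with $\lambda>0$ and $f$ of wave number $k$. Set $u=\nabla f$ and $\hat u_p=N^{-1/2}\sum_je^{-ipj}u_j$. Then $\hat u_0=0$ by definition of $Y$. Moreover $u\circ\tau=e^{-ik}\tau u$, so the function $\hat u_p$ has wave number $k-p$, and $\cD(\hat u_p)\geq\eps(k-p)\|\hat u_p\|^2$. By \eqref{eq:bochner} and \eqref{eq:WJ},
$$
\lambda\sum_{p\neq0}\|\hat u_p\|^2=\mathcal J(u)\geq\sum_{p\neq0}\Big[\Big(1-\frac{4\omega_N(p)}K\Big)\cD(\hat u_p)+\frac{\omega_N(p)}K\|\hat u_p\|^2\Big].
$$
The coefficients are nonnegative by \eqref{eq:omega}. Hence there exists $p\neq0$ such that
\begin{equation}\label{eq:rec}
\lambda\geq\Big(1-\frac{4\omega_N(p)}K\Big)\eps(k-p)+\frac{\omega_N(p)}K .
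\end{equation}
In particular $\lambda\geq\omega(2\pi/N)/(2K)\geq\pi^2/(2KN)$.

Now let $m=\min_{k\neq0}\eps(k)/\omega(k)$, and apply \eqref{eq:rec} to $\lambda=\eps(k)$ for a minimizing $k$. This gives
$$
m\,\omega(k)\geq m\,\omega(k-p)+\frac{\omega_N(p)}K(1-20m).
$$
If $m\leq1/40$, the subadditivity of $\omega$ and \eqref{eq:omega} give $m\,\omega(p)\geq\omega(p)/(4K)$. If not, then $m>1/40\geq1/(4K)$.
\end{proof}

\section{Lower bound on the spectrum}\label{sec2}

Here is the main result.

\begin{thm}\label{thm:main}
Let $v$ satisfy \eqref{eq:hyp}. There exists $c>0$, depending only on $v$, such that for all $N\geq2$ and all $P\in\frac{2\pi}N\Z$,
$$
E_N(P)-E_N(0)\geq\frac{P^2}N+c\,\omega(P).
$$
In particular \eqref{eq:landau} holds. Moreover the spectral gap of $H_N$ lies between $c/N$ and $4\pi^2/N$.
\end{thm}

The proof rests on two propositions. Given $M>0$, for $j\in\Z_N$ and $1\leq n\leq N$ we let
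$$
G_{j,n}=\Big\{y\in Y:\ \sum_{i=j}^{j+n-1}e^{bg_i}\leq Mn\Big\}.
$$
On this set the chain of particles from $j$ to $j+n$ is stiff on average. The first proposition states that \eqref{eq:WJ} holds as soon as avoiding such a set costs a fixed amount of energy. The second states that this is the case for the gas.

\begin{prop}\label{prop:WJ}
Let $V$ be a regular potential such that $V-\kappa\sum_je^{-bg_j}$ is convex. Suppose that, as quadratic forms,
\begin{equation}\label{eq:hardy}
2(h-\cE)+\one_{G_{j,n}}\geq\tfrac12,\qquad j\in\Z_N,\ 1\leq n\leq N .
\end{equation}
Then \eqref{eq:WJ} holds with $K=\max\{6M/(\kappa b^2),\,384\}$.
\end{prop}

\begin{prop}\label{prop:block}
Let $v$ satisfy \eqref{eq:hyp} and let $V$ be given by \eqref{eq:V}. There exists $M$, depending only on $v$, such that $2(h-\cE)+\one_{G_{j,n}}\geq\frac34$ for all $j$ and all $n\leq N$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
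Fix $N$ and let $V_\eta$ be the regular potentials of Proposition~\ref{prop:approx}. There are finitely many sets $G_{j,n}$, so by Propositions~\ref{prop:block} and~\ref{prop:approx} the potential $V_\eta$ satisfies \eqref{eq:hardy} for small $\eta$. Propositions~\ref{prop:WJ} and~\ref{prop:crit} then apply to it, with $K$ depending only on $v$. Letting $\eta\to0$, we find that $\eps\geq\omega/(4K)$ and that the gap of $h$ is at least $\pi^2/(2KN)$.

The first claim follows from \eqref{eq:boost}, and \eqref{eq:landau} from $\omega(P)\geq\pi|P|/2$ on $[-\pi,\pi]$. An excited state of $H_N$ either comes from an excited state of $h$, or is the ground state of $h$ boosted by some nonzero $P\in2\pi\Z$. In the latter case its excitation energy is $P^2/N$, whose least value is $4\pi^2/N$. This gives both bounds on the gap.
\end{proof}

\begin{rem}
Up to a constant factor, $\omega$ is the dispersion of hole excitations in the free Fermi gas. Theorem~\ref{thm:upper} below shows that it has the right order for every $P$.
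\end{rem}

\subsection{Restoring convexity}

We first express $A$ through the Hessian of $V$. Differentiating the ground state equation twice is a classical way to obtain dimension-free convexity bounds, see \cite{Sj}. Averaging a degenerate Hessian along the dynamics is in the spirit of \cite{MO,Dar}. For the classical Riesz gas, a comparison of the Hessian with a fractional Laplacian on the labels appears in \cite{Bou}.

\begin{proof}[Proof of Proposition~\ref{prop:WJ}]
Set $a(r)=\kappa b^2e^{-br}$ and $M'=M/(\kappa b^2)$. It is enough to consider real fields.

\smallskip

{\bf 1.} The equation $h\Psi=\cE\Psi$ reads $V-\cE=\frac14|\nabla U|^2-\frac12\Delta U$. Differentiating it twice gives
$$
A^2-\cL A=2\nabla^2V .
$$
Fix $y,u\in Y$. Let the diffusion $X$ start from $y$, and let $w$ solve $\dot w(t)=-A(X_t)w(t)$ with $w(0)=u$. By It\^o's formula,
$$
\langle w(t),A(X_t)w(t)\rangle+\int_0^t\Big(|\dot w(s)|^2+2\langle w(s),\nabla^2V(X_s)w(s)\rangle\Big)ds
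$$
is a local martingale. It is nonnegative, hence a supermartingale. By the assumption on $V$ we obtain
\begin{equation}\label{eq:rep}
\langle u,A(y)u\rangle\geq\mathbb E_y\int_0^\infty\big(|\dot w(t)|^2+2\mathcal W(t)\big)dt,\qquad
\mathcal W(t)=\sum_{i}a(g_i(X_t))\,|w_{i+1}(t)-w_i(t)|^2 .
\end{equation}

\smallskip

{\bf 2.} Suppose that $X_t\in G_{j,n}$. The Cauchy--Schwarz inequality along the segment of labels from $j$ to $j+n$ gives
$$
|w_{j+n}(t)-w_j(t)|^2\leq M'n\sum_{i=j}^{j+n-1}a(g_i(X_t))\,|w_{i+1}(t)-w_i(t)|^2 .
$$
Each bond lies on $n$ of these segments. Comparing $u$ with $w(t)$ at both ends of the segment and summing over $j$, we get
$$
\sum_j\one_{G_{j,n}}(X_t)\,|u_{j+n}-u_j|^2\leq3M'n^2\,\mathcal W(t)+6\,|w(t)-w(0)|^2 .
$$
We multiply by $n^{-3}$, integrate over $t\in[n,2n]$ and sum over $n\leq N$. For all $t>0$,
$$
\sum_{t/2\leq n\leq t}\frac1n\leq2,\qquad\sum_{t/2\leq n\leq t}\frac1{n^3}\leq\frac8{t^2}.
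$$
So the right-hand side contributes at most
$$
6M'\int_0^\infty\mathcal W\,dt+48\int_0^\infty\frac{|w(t)-w(0)|^2}{t^2}dt\leq6M'\int_0^\infty\mathcal W\,dt+192\int_0^\infty|\dot w|^2dt,
$$
by Hardy's inequality. Taking expectations and using \eqref{eq:rep}, we obtain
\begin{equation}\label{eq:pointwise}
\sum_{n=1}^N\sum_j\frac{\chi_{j,n}(y)}{n^2}\,|u_{j+n}-u_j|^2\leq\frac K2\,\langle u,A(y)u\rangle,
\qquad \chi_{j,n}=\frac1n\int_n^{2n}Q_t\one_{G_{j,n}}\,dt .
\end{equation}

\smallskip

{\bf 3.} The weights $\chi_{j,n}$ may be small at some points $y$, and this is where the diffusion term is used. For $z\in\mathcal C_c^\infty(Y)$ let $\zeta=(Q_tz^2)^{1/2}$. Then $\|\zeta\|=\|z\|$, and the gradient bound gives
$$
|\nabla\zeta|^2\leq\frac{\big(Q_t(|z|\,|\nabla z|)\big)^2}{Q_tz^2}\leq Q_t|\nabla z|^2,
$$
so that $\cD(\zeta)\leq\cD(z)$. We apply \eqref{eq:hardy} to $\zeta\Psi$, use the symmetry of $Q_t$ and average over $t\in[n,2n]$. The result is
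$$
\frac12\|z\|^2\leq2\,\cD(z)+\int\chi_{j,n}\,z^2\,d\mu,
$$
and by density it holds for all $z\in H^1(\mu)$. Given a field $u\in H^1(\mu)$, we take $z=u_{j+n}-u_j$, divide by $n^2$ and sum over $j$ and $n$. Together with \eqref{eq:pointwise}, applied at each $y$ to the vector $u(y)$, this is \eqref{eq:WJ}.
\end{proof}

\subsection{Energy of clusters and holes}

We return to the potential \eqref{eq:V}. A \emph{state} is a normalized function $\Phi$ in the form domain of $h$, and $\langle\cdot\rangle_\Phi$ denotes the expectation of a function or of a quadratic form in this state. The first lemma expresses that the pressure of the gas is bounded above and below.

\begin{lem}\label{lem:pressure}
There exists $B$, depending only on $v$, such that $\cE\leq BN$ and the following holds. Let $\delta\in\R^{\Z_N}$ and $s=\sum_j\delta_j$. Let $\Phi$ be a state such that $g+\delta$ has positive coordinates a.e. on $\{\Phi\neq0\}$. Then
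$$
\langle h-\cE\rangle_\Phi\geq\langle V(g)-V(g+\delta)\rangle_\Phi+
\begin{cases}-Bs&\text{if }s\geq0,\\ |s|&\text{if }s\leq0.\end{cases}
$$
\end{lem}

\begin{proof}
For $\ell>0$, define $h_\ell$ in the same way as $h$ but with $g_j=\ell/N+y_{j+1}-y_j$, and let $\cE(\ell)\geq0$ be its lowest eigenvalue. The map $g\mapsto g+\delta$ is a translation in $y$. It turns $\Phi$ into a trial function for $h_{N+s}$ with the same kinetic energy, so
$$
\langle h\rangle_\Phi\geq\cE(N+s)+\langle V(g)-V(g+\delta)\rangle_\Phi .
$$
It remains to bound $\cE(N+s)-\cE(N)$ from below.

Let $\ell<N$. The kinetic energy of the ground state of $h_\ell$ is at least that of free fermions, namely $\pi^2(N^3-N)/(3\ell^2)$. Dilating this state to length $N$ multiplies its kinetic energy by $\ell^2/N^2$ and lowers its potential energy. Hence
$$
\cE(\ell)-\cE(N)\geq\frac{\pi^2}3(N^3-N)\Big(\frac1{\ell^2}-\frac1{N^2}\Big)\geq\frac{\pi^2}2(N-\ell)\geq N-\ell .
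$$

Next, $\cE(\cdot)$ is convex, by the argument of \cite[Sec.~6]{BL}. Indeed the potential of $h_\ell$, extended by $+\infty$ outside the simplex, is jointly convex in $(y,\ell)$. By Pr\'ekopa's theorem, marginals of log-concave functions are log-concave. Applied to the Trotter product formula, it shows that $\langle\varphi,e^{-th_\ell}\varphi\rangle$ is log-concave in $\ell$ for a Gaussian function $\varphi$. Finally $\cE(\ell)=-\lim_{t\to\infty}t^{-1}\log\langle\varphi,e^{-th_\ell}\varphi\rangle$.

To bound $\cE(N/2)$, take a normalized $\gamma\in\mathcal C_c^\infty(-\frac18,\frac18)$ and restrict the function $\prod_j\gamma(z_j)$ on $\R^N$ to the hyperplanes parallel to $Y$. All gaps are at least $1/4$ on its support, so
$$
\cE(N/2)\leq N\int\gamma'^2+N\sum_{n\geq1}v(n/4)=:BN/2 .
$$
Thus $\cE(N)\leq BN$ and, by convexity, $\cE(N)-\cE(N+s)\leq Bs$ for $s\geq0$.
\end{proof}

The second lemma is a version of Agmon's estimate \cite{Ag}. For an open set $O\subset\Sigma$, let $h_O$ be the operator obtained by restricting the form of $h$ to functions which vanish outside $O$. We say that a state has \emph{level $\Lambda$} if, for some $O$, it lies in the spectral subspace of $h_O-\cE$ for the interval $[0,\Lambda]$.

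\begin{lem}\label{lem:agmon}
Let $\beta>0$ and let $F$ be a function on $Y$ with $|\nabla F|^2\leq2$. Suppose that $\langle h-\cE\rangle\geq\Lambda+8\beta^2$ in every state supported in $\{F\geq0\}$. Then $\langle e^{2\beta F}\rangle_\Phi\leq4$ for every state $\Phi$ of level $\Lambda$.
\end{lem}

\begin{proof}
Let $\Pi$ be the spectral projection in question, $W=(e^{\beta F}-1)_+$, and let $m$ be the operator norm of $W\Pi$. It is finite because $\Sigma$ is bounded. For a state $\Phi=\Pi\Phi$, the localization formula gives, with norms in $L^2(dy)$,
$$
(\Lambda+8\beta^2)\|W\Phi\|_2^2\leq\operatorname{Re}\langle W\Phi,W(h_O-\cE)\Phi\rangle+\big\||\nabla W|\Phi\big\|_2^2\leq\Lambda m^2+4\beta^2(m^2+1).
$$
Here we used that $(h_O-\cE)\Phi$ lies in the range of $\Pi$, and that $|\nabla W|^2\leq2\beta^2(W+1)^2$. Taking the supremum over $\Phi$ gives $m\leq1$. We conclude since $e^{\beta F}\leq W+1$.
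\end{proof}

We now show that dense clusters are unlikely at low energy, and deduce that large holes are expensive.

\begin{lem}\label{lem:cluster}
There exists $\theta>0$, depending only on $v$, such that for every state $\Phi$ of level $\Lambda$, all $j$ and all $n\geq\max\{1/\theta,\Lambda+8\}$,
$$
\langle\one_{\{d_{j,n}\leq\theta n\}}\rangle_\Phi\leq4e^{-2\theta n}.
$$
\end{lem}

\begin{proof}
We take $\theta<1/4$. If $n>N$ then $d_{j,n}\geq N\lfloor n/N\rfloor>n/2$ and there is nothing to prove.

Let $1/\theta\leq n\leq N$ and suppose that $d_{j,n}\leq2\theta n$. The points $x_j,\dots,x_{j+n}$ are then covered by at most $3\theta n$ unit intervals. By the Cauchy--Schwarz inequality, at least $\frac n2(\frac1{3\theta}-1)$ pairs of them are within distance $1$. Let $\delta$ add $1$ to each of the gaps $g_j,\dots,g_{j+n-1}$. No term of \eqref{eq:V} increases, and by convexity each of these pairs loses at least $v(1)-v(2)>0$. By Lemma~\ref{lem:pressure}, every state supported in $\{d_{j,n}\leq2\theta n\}$ satisfies
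$$
\langle h-\cE\rangle\geq\frac n2\Big(\frac1{3\theta}-1\Big)\big(v(1)-v(2)\big)-Bn\geq n,
$$
provided $\theta$ is small enough. It remains to apply Lemma~\ref{lem:agmon} with $F=2\theta n-d_{j,n}$ and $\beta=1$.
\end{proof}

\begin{lem}\label{lem:hole}
For every $\Lambda>0$ there exists $R$, depending only on $v$ and $\Lambda$, such that $\langle h-\cE\rangle\geq\Lambda$ in every state supported in $\{g_j\geq R\}$.
\end{lem}

\begin{proof}
By symmetry we take $j=0$. Let $s=\Lambda+1$, $R\geq2s$ and $O=\Sigma\cap\{g_0>R\}$. If the conclusion fails for this $R$, then the ground state $\Phi$ of $h_O$ has level $\Lambda$. We shrink the hole by $s$, that is, we take $\delta_0=-s$ and $\delta_i=0$ for $i\neq0$. Lemma~\ref{lem:pressure} gives
\begin{equation}\label{eq:cross}
\langle V(g+\delta)-V(g)\rangle_\Phi\geq s-\Lambda=1 .
\end{equation}

Let $m_{j,n}$ be the number of multiples of $N$ in $[j,j+n)$, so that $\sum_{j\in\Z_N}m_{j,n}=n$. Let $\phi=-v'_+$, which is nonincreasing. On $O$ we have $d_{j,n}\geq m_{j,n}R\geq2m_{j,n}s$. Hence, when $m_{j,n}\geq1$,
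$$
v(d_{j,n}-m_{j,n}s)-v(d_{j,n})\leq m_{j,n}\,s\,\phi(d_{j,n}/2)\qquad\text{and}\qquad d_{j,n}\geq R .
$$
The left-hand side of \eqref{eq:cross} is therefore at most
$$
s\sum_{n\geq1}n\,\phi\Big(\frac{\max\{R,\theta n\}}2\Big)+s\,\phi\Big(\frac R2\Big)\sum_{n\geq1}n\max_j\langle\one_{\{d_{j,n}\leq\theta n\}}\rangle_\Phi .
$$
Since $v$ is integrable at infinity, $\int_1^\infty r\phi(r)\,dr<\infty$. So the first term tends to $0$ as $R\to\infty$, by dominated convergence. By Lemma~\ref{lem:cluster}, the last sum is bounded by a constant depending only on $v$ and $\Lambda$, so the second term also tends to $0$. Both bounds are uniform in $N$, and they contradict \eqref{eq:cross} for large $R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:block}]
Let $R$ be given by Lemma~\ref{lem:hole} for $\Lambda=1+2b^2$. By Lemma~\ref{lem:agmon} with $F=g_i-R$ and $\beta=b/2$, every state of level $1$ satisfies $\langle e^{bg_i}\rangle\leq4e^{bR}$ for all $i$.

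Take $M=32e^{bR}$, write $G=G_{j,n}$, and let $\Pi$ be the spectral projection of $h-\cE$ on $[0,1]$. For any state $\Phi$, Markov's inequality gives $\|\one_{G^c}\Pi\Phi\|_2^2\leq1/8$. Also $\|\Phi-\Pi\Phi\|_2^2\leq\langle h-\cE\rangle_\Phi$. Hence
$$
1-\langle\one_G\rangle_\Phi=\|\one_{G^c}\Phi\|_2^2\leq\tfrac14+2\langle h-\cE\rangle_\Phi .\qedhere
$$
\end{proof}

\section{Fluctuations and upper bound}\label{sec3}

In this section $\Psi$ is the ground state of $H_N$ and $\langle\cdot\rangle$ is the expectation in this state. Its one-particle density is constant, by translation invariance. The static structure factor is
$$
S(q)=\frac1N\Big\langle\Big|\sum_je^{iqx_j}\Big|^2\Big\rangle,\qquad q\in\tfrac{2\pi}N\Z\setminus\{0\}.
$$
Theorem~\ref{thm:main} implies that the ground state is hyperuniform, and that particle positions fluctuate at most logarithmically.

\begin{cor}\label{cor:fluct}
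Under \eqref{eq:hyp} there exists $C$, depending only on $v$, such that
$$
S(q)\leq C|q|\quad\text{for }0<|q|\leq\pi,\qquad\qquad\big\langle(x_{j+n}-x_j-n)^2\big\rangle\leq C\log(1+n)\quad\text{for }n\geq1 .
$$
\end{cor}

\begin{proof}
For a Lipschitz function $F$, the form of $H_N-E_N(0)$ at $F\Psi$ equals $\langle|\nabla F|^2\rangle$, and the same holds for $h-\cE$. With $F=\sum_je^{iqx_j}$, which has momentum $q$, this gives $\big(E_N(q)-E_N(0)\big)S(q)\leq q^2$.

For $p\neq0$, the function $F=\hat y_p=N^{-1/2}\sum_je^{-ipj}y_j$ has wave number $-p$ and $|\nabla F|=1$. So $\langle|\hat y_p|^2\rangle\leq1/\eps(p)$, and
$$
\big\langle(y_{j+n}-y_j)^2\big\rangle\leq\frac1N\sum_{p\neq0}\frac{4\sin^2(np/2)}{c\,\omega(p)}\leq C\log(1+n).\qedhere
$$
\end{proof}

For the reverse bounds we assume that $v$ is $\mathcal C^2$ and that, for some constant $C_0$,
\begin{equation}\label{eq:hyp2}
r^2v''(r')\leq C_0\big(v(r)+(1+r)^{-2}\big)\qquad\text{whenever }r/2\leq r'\leq2r .
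\end{equation}
This holds for the power law, Yukawa and exponential potentials.

\begin{thm}\label{thm:upper}
Assume \eqref{eq:hyp} and \eqref{eq:hyp2}. There exist $c,C>0$, depending only on $v$, such that for all $N\geq2$ and all $P$,
$$
c\,\omega(P)\leq E_N(P)-E_N(0)-\frac{P^2}N\leq C\,\omega(P).
$$
Moreover $c|q|\leq S(q)\leq C|q|$ for $0<|q|\leq\pi$.
\end{thm}

\begin{proof}
We use the classical sum rule argument, see \cite{Fey,PS}. Fix $q\in\frac{2\pi}N\Z$ with $0<|q|\leq\pi$, and write $H'=H_N-E_N(0)$.

\smallskip

{\bf 1.} For $|t|\leq1/2$, let $\Theta(x)=x+tq^{-1}\sin(qx)$, a diffeomorphism of the circle. Define the normalized function $\Psi_t$ by
$$
\Psi_t(\Theta(x_1),\dots,\Theta(x_N))=\Psi(x)\prod_j\Theta'(x_j)^{-1/2}.
$$
Its energy is
$$
\mathcal H(t)=\sum_j\int\frac1{\Theta'(x_j)^2}\Big|\partial_j\Psi-\frac{\Theta''(x_j)}{2\Theta'(x_j)}\Psi\Big|^2dx+\sum_{j,n}\big\langle v\big(\Theta(x_{j+n})-\Theta(x_j)\big)\big\rangle .
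$$
The second derivative in $t$ of the first sum is at most $C(\cE+N)$. In the second sum the argument of $v$ is $d_{j,n}(1+t\sigma)$, where $|\sigma|\leq1$ and $\sigma$ does not depend on $t$. By \eqref{eq:hyp2},
$$
\mathcal H(t)+\mathcal H(-t)-2\mathcal H(0)\leq Ct^2\Big(\cE+N+\sum_{j,n}\langle(1+d_{j,n})^{-2}\rangle\Big)\leq CNt^2 ,
$$
where the last step uses Lemmas~\ref{lem:pressure} and~\ref{lem:cluster}. Since $\mathcal H(-t)\geq\mathcal H(0)$, we get $\langle\Psi_t,H'\Psi_t\rangle\leq CNt^2$.

\smallskip

{\bf 2.} Let $F=\sum_j\cos(qx_j)$. Then $F\Psi$ is orthogonal to $\Psi$, and we set $m_k=\langle F\Psi,(H')^kF\Psi\rangle$ for $k=-1,0,1$. We have $m_0=NS(q)/2$ and $m_1=Nq^2/2$.

As $t\to0$ with $N$ fixed, $\langle\Psi_t,F\Psi_t\rangle=-Nt/2+O(t^2)$ because the density is constant. Also $\|\Psi_t-\Psi\|_2=O(t)$ because $\Psi\in H^1$. Thus $\langle\Psi_t,F\Psi\rangle=-Nt/4+O(t^2)$. By the Cauchy--Schwarz inequality the square of this quantity is at most $m_{-1}\langle\Psi_t,H'\Psi_t\rangle$, so step {\bf 1} gives $m_{-1}\geq cN$.

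\smallskip

{\bf 3.} The function $F\Psi$ has momenta $\pm q$. With $\lambda=E_N(q)-E_N(0)$ we therefore have
$$
\lambda^2m_{-1}\leq\lambda m_0\leq m_1 .
$$
This gives $\lambda\leq C|q|$ and $S(q)\geq c\lambda$. As $\eps$ is $2\pi$-periodic, the theorem follows from \eqref{eq:boost}, Theorem~\ref{thm:main} and Corollary~\ref{cor:fluct}.
\end{proof}

\appendix

\section{Approximation by regular potentials}

The walls of $\Sigma$ and the singularity of $v$ are removed by a standard convex regularization. No uniformity in $N$ is needed here.

\begin{prop}\label{prop:approx}
Let $v$ satisfy \eqref{eq:hyp} and fix $N$. There are regular potentials $V_\eta$, $\eta>0$, such that $V_\eta-\kappa\sum_je^{-bg_j}$ is convex and the operators $h_\eta=-\Delta+V_\eta$ on $L^2(Y)$ have the following properties as $\eta\to0$:
\begin{enumerate}
\item for every bounded measurable real function $f$, each eigenvalue of $h_\eta+f$ converges to the corresponding eigenvalue of $h+f$;
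\item the same holds for the restrictions of $h_\eta$ and $h$ to any given wave number.
\end{enumerate}
\end{prop}

\begin{proof}
The function $v(r)-\kappa e^{-br}$ is convex and tends to $0$ at infinity, so it is nonnegative. Hence $V^0=V-\kappa\sum_je^{-bg_j}$ is convex and nonnegative on $\Sigma$. Its Moreau envelope
$$
V^0_\eta(y)=\inf_{z\in\Sigma}\big\{V^0(z)+|y-z|^2/\eta\big\}
$$
is convex, nonnegative and $\tau$-invariant, with a Lipschitz gradient. As $\eta\downarrow0$ it increases to $V^0$ on $\Sigma$ and to $+\infty$ outside $\overline\Sigma$. Convolving it with a radial mollifier of small enough support changes it by at most $\eta$, uniformly on $Y$. We add $\kappa\sum_je^{-bg_j}$ to the result, and this defines $V_\eta$. It is regular, because $\sum_je^{-bg_j}$ tends to $+\infty$ at infinity in $Y$.

Since $V_\eta\leq V+\eta$ on $\Sigma$, the min-max principle bounds the upper limits of the eigenvalues by those of $h+f$.

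Conversely, let $\Phi_\eta$ be normalized functions with bounded $h_\eta$-energies. They are bounded in $H^1(Y)$ and, since $V_\eta\geq\kappa\sum_je^{-bg_j}$, relatively compact in $L^2(Y)$. By Fatou's lemma, the limit of any subsequence converging in $L^2(Y)$ vanishes outside $\overline\Sigma$, so it belongs to $H_0^1(\Sigma)$. Its $h$-energy is at most the lower limit of the $h_\eta$-energies. Convergence in $L^2$ preserves orthonormality and wave numbers. Applying this to linear combinations of the first eigenfunctions gives the reverse inequalities.
\end{proof}

\end{document}
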